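\documentclass{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbr}{\mathbb R}
\newcommand{\bbf}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\lam}{\lambda}
\newcommand{\Gam}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Cosine Transforms of Positive Measures]{Cosine Transforms of Positive Measures and the Sharp Distance to Zonoids}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Suppose that a norm on $\bbr^n$ is equivalent to $(T^\lam\mu)^{1/\lam}$, where
\[(T^\lam\mu)(x)=\int_{S^{n-1}}|x\cdot v|^\lam\,d\mu(v)\]
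is the $\lam$-cosine transform of a positive measure and $\lam<1$ is fixed. Such a norm is within a factor $O(\log n)$ of the support function of a zonoid. We prove that $\log n$ is the exact order. More generally, the largest cost of passing from the exponent $\lam$ to an exponent $q\in(\lam,1]$ has order $1+(1-\lam)\min\{\log n,(1-q)^{-1}\}$. This is the sharp finite-dimensional form of Kwapie\'n's problem on Banach subspaces of $L_0$, and it implies a negative answer to that problem. The extremal norms are built from the triangular projection and a lossless expander with a large abelian group of symmetries.
\end{abstract}

\maketitle

\section{Introduction}

For a finite Borel measure $\mu$ on the unit sphere $S^{n-1}$ and $\lam>-1$, the $\lam$-cosine transform of $\mu$ is the homogeneous function
\be\label{cos}
(T^\lam\mu)(x)=\int_{S^{n-1}}|x\cdot v|^\lam\,d\mu(v),\qquad x\in\bbr^n\setminus\{0\}.
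\ee
The linear theory of this operator is governed by its multiplier on spherical harmonics. That theory extends to Stiefel and Grassmann manifolds; see Ournycheva and Rubin \cite{OR}, Alesker \cite{A}, and \'Olafsson and Pasquale \cite{OP}. The applications to convex geometry and Banach spaces concern the image of the cone of \emph{positive} measures, which is much harder to read off from the multiplier. For $\mu\ge0$, the functions $T^1\mu$ are the support functions of centered zonoids. For $\lam>0$, the functions $(T^\lam\mu)^{1/\lam}$ are the quasi-norms of finite-dimensional subspaces of $L_\lam$. The limit $\lam\to-1$ leads to intersection bodies \cite{Ko2}. This article determines how much these classes differ on the set of norms.

Let $X=(\bbr^n,\|\cdot\|)$ be a normed space and let $-1<\lam\le 1$, $\lam\ne0$. We denote by $c_\lam(X)$ the infimum of all $K$ for which there is a measure $\mu\ge0$ with
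\be\label{dist}
\|x\|\le (T^\lam\mu)(x)^{1/\lam}\le K\|x\|,\qquad x\ne0 .
\ee
For $\lam>0$ this is the least distortion of a linear embedding of $X$ into $L_\lam$. In particular, $c_1(X)$ is the Banach--Mazur distance from the dual ball of $X$ to the class of zonoids.

By the theorems of Nikishin \cite{Ni} and Maurey \cite{Ma}, $c_q(X)\le C(\lam,q)\,c_\lam(X)$ for $0<\lam<q<1$. Kalton and Koldobsky \cite{KK2} extended the factorization theorem to negative exponents. They deduced that convex intersection bodies are uniformly isomorphic to unit balls of subspaces of $L_q$ for each $q\in(0,1)$. These results stop short of $q=1$. In 1969 Kwapie\'n \cite{Kw} asked whether every Banach space which embeds into $L_0$ also embeds into $L_1$. By \cite{AMM}, the spaces in question are those which embed uniformly into a Hilbert space. Kalton \cite{Ka} proved that $X$ embeds into $L_1$ if and only if $\ell_1(X)$ embeds into $L_0$. The isometric version of the question has a negative answer \cite{Ko1}, \cite{KK1}. In dimension $n$ the known estimate is $c_1(X)\le C(\lam)\,c_\lam(X)\log n$; see Andoni, Krauthgamer and Razenshteyn \cite{AKR}, where the problem arises in the theory of sketching.

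We show that the logarithm is necessary, and we find the order of growth in all three parameters.

\begin{theorem}\label{main}
Let $n\ge2$ and $-1<\lam_0\le\lam<q\le1$, where $\lam,q\ne0$. Then
\be\label{order}
\sup_{\dim X=n}\ \frac{c_q(X)}{c_\lam(X)}\ \asymp\ 1+(1-\lam)\min\Big\{\log n,\ \frac1{1-q}\Big\},
\ee
with constants depending only on $\lam_0$. In particular, for fixed $\lam<1$ and $q=1$ the supremum has order $\log n$.
\end{theorem}

The main content is the lower bound. One space in each dimension is extremal for all exponents.

\begin{theorem}\label{exam}
For every $n\ge2$ there is an $n$-dimensional normed space $X$ such that, with absolute constants,
\[c_q(X)\asymp\min\Big\{\log n,\ \frac1{1-q}\Big\}\qquad\text{for all }-1<q\le1,\ q\neq0 .\]
\end{theorem}

Unit balls of subspaces of $L_{1/2}$ are intersection bodies \cite{Ko2}. Hence the unit ball of this space is within an absolute constant of an intersection body, while its distance to every polar zonoid is at least $c\log n$. Subspaces of $L_{1/2}$ also admit sketches of constant size, so the factor $\log n$ in the $\ell_1$-embedding theorem of \cite{AKR} cannot be improved. The examples can be assembled into one space, which answers Kwapie\'n's question.

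\begin{corollary}\label{kw}
There is a separable Banach space whose least distortion in $L_q$ has order $(1-q)^{-1}$ for $0<q<1$, and which is not isomorphic to a subspace of $L_1$.
\end{corollary}

We briefly explain the construction. It uses two operators on vector-valued functions on a finite set. The first, $P$, is a martingale transform which acts on a certain space of $N\times N$ matrices as the triangular projection. It has weak type $(1,1)$, so $\|Pf\|_{1/2}$ is dominated by the convex quantity $[f]=\min\{\|g\|_1:Pg=Pf\}$. The second, $Q$, is the parity check operator of an expander, and it commutes with $P$. The central estimate is
\be\label{key}
[f]\le C\,\big(\|Qf\|_1+\|Pf\|_{1/2}\big).
\ee
It shows that the seminorm $\|Qf\|_1+[f]$ embeds into $L_{1/2}$. On the other hand, Hardy's inequality for triangular matrices forces distortion $\log N$ in $L_1$. The expander has size polynomial in $N$, and this is the reason why the final bound is sharp.

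Several ingredients come from earlier work. The logarithmic growth of the triangular projection goes back to Kwapie\'n and Pe\l czy\'nski \cite{KP}, and the matrix Hardy inequality is due to Shields \cite{Sh}. The use of an operator on $L_1$ which detects concentrated functions and has a reflexive kernel was suggested by Bourgain's paper \cite{Bo}. It is known that parity checks of expanders detect concentration in $\ell_1$ \cite{BG}, \cite{GLR}. The new point in (\ref{key}) is that they do so in the quotient seminorm $[\,\cdot\,]$, which is not a lattice norm.

Section 2 collects auxiliary facts and constructs the expander. In Section 3 we define the projection $P$. Section 4 contains the proof of (\ref{key}) and the construction of the extremal spaces. In Section 5 we obtain the matching upper bounds and prove the results stated above.

\section{Preliminaries}

\subsection{Notation}
The letters $C,c$ denote positive constants, which are absolute unless stated otherwise. We write $a\lesssim b$ if $a\le Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Euclidean norms are denoted by $|\cdot|$ and cardinalities by $\#$. We set $\|F\|_r=(\int|F|^r)^{1/r}$ for every real $r\ne0$. For a matrix $a$, the transpose is $a'$, the trace norm is $\|a\|_{\rm tr}=\tr\,(a'a)^{1/2}$, and the Hilbert--Schmidt norm is $\|a\|_{\rm HS}$.

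\subsection{Stable laws}
If $\xi$ is a nonzero random vector with $\Ex|\xi|^\lam<\infty$, then $\Ex|x\cdot\xi|^\lam=(T^\lam\mu)(x)$, where $\mu$ is the law of $\xi/|\xi|$ weighted by $|\xi|^\lam$. For the same reason, $c_\lam(X)$ does not depend on the choice of coordinates.

For $0<q\le2$, a standard $q$-stable variable $\theta$ is defined by $\Ex e^{is\theta}=e^{-|s|^q}$. We have $0<\|\theta\|_\lam<\infty$ for $-1<\lam<q$, $\lam\neq 0$. By L\'evy's theorem, $\exp(-T^q\nu)$ is the characteristic function of a random vector $\xi$ for every $\nu\ge0$. The variable $x\cdot\xi$ then has the law of $(T^q\nu)(x)^{1/q}\theta$. Taking moments of order $\lam$, we get
\be\label{mono}
c_\lam(X)\le c_q(X),\qquad -1<\lam<q\le1,\quad q>0 .
\ee
We also use the classical fact that $L_q$, and the space of Hilbert-valued $L_q$ functions, embed isometrically into $L_\lam$ for $0<\lam\le q\le2$.

\subsection{Triangular matrices}

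\begin{lemma}[\cite{Sh}]\label{hardy}
If $a=(a_{ij})$ is a real upper triangular matrix, then
\[\sum_{i\le j}\frac{|a_{ij}|}{j-i+1}\le\pi\,\|a\|_{\rm tr}.\]
\end{lemma}

\begin{proof}
By continuity we may assume that $a$ is invertible. Write $(a'a)^{1/2}=t't$ with $t$ upper triangular, and set $b=at^{-1}$. Then $b$ is upper triangular and $\|b\|_{\rm HS}^2=\|t\|_{\rm HS}^2=\|a\|_{\rm tr}$. By Hilbert's inequality, the sum does not exceed
\[\sum_m\sum_{i\le m\le j}\frac{|b_{im}|\,|t_{mj}|}{(m-i)+(j-m)+1}
\le\pi\sum_m\Big(\sum_i b_{im}^2\Big)^{1/2}\Big(\sum_j t_{mj}^2\Big)^{1/2}.\]
It remains to apply the Cauchy--Schwarz inequality in $m$.
\end{proof}

\subsection{Expanders with a group action}
Throughout the paper,
\be\label{const}
k=2^{12},\qquad d=k^2,\qquad D=2k^2,\qquad \eps=4/k .
\ee
For an integer $L\ge2$ we put $\Gam=\bbf_2^L$ and $N=\#\Gam=2^L$.

We need the following published result \cite{KLN}, \cite{Lu}: the simple groups $SL_2(\bbf_{2^L})$, $L\ge2$, have generating sets of bounded size whose Cayley graphs form a family of expanders. Pass to the lazy random walk and take a fixed power of it. This gives, for each $\rho>0$, an integer $M=M(\rho)$ with the following property. Every group $G=SL_2(\bbf_{2^L})$ contains a list $s_1,\dots,s_M$, with repetitions allowed, such that the operator
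\be\label{av}
(\mathcal M\varphi)(x)=\frac1M\sum_{j=1}^M\varphi(xs_j)
\ee
has norm at most $\rho$ on the functions in $\ell_2(G)$ with zero mean. By repeating the list, we may assume that $D$ divides $M$.

The next lemma is an equivariant version of the construction of lossless expanders in \cite{Go}, \cite{CRT}.

\begin{lemma}\label{expand}
There are absolute constants $\Delta$ and $\delta\in(0,1)$ such that for every $L\ge2$ one can find finite sets $V,W$ with free actions of $\Gam$, and equivariant maps $p_1,\dots,p_d:V\to W$, with the following properties.

{\rm(a)} $\#V\le\Delta N^3$ and $\#W=\#V/2$.

{\rm(b)} $W$ is the disjoint union of the sets $p_\alpha(V)$. Every point of $p_\alpha(V)$ has exactly $D$ preimages, and they lie in distinct $\Gam$-orbits.

{\rm(c)} If $S\subset V$ and $\#S\le\delta\,\#V$, then $\partial S=\bigcup_\alpha p_\alpha(S)$ satisfies $\#\partial S\ge(1-\eps)\,d\,\#S$.
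\end{lemma}

\begin{proof}
Put $\delta_0=(e\,2^{k+4}D^2)^{-1}$. We first claim that every set $\mathcal A$ whose cardinality $\Delta$ is divisible by $D$ has $k$ partitions $\mathcal P_1,\dots,\mathcal P_k$ into blocks of size $D$ with the following property: each subset with $r\le\delta_0\Delta$ elements meets at least $(k-2)r$ of the blocks of these partitions, counted together.

Choose the partitions independently and uniformly. Fix a subset with $r$ elements and reveal the positions of its elements one at a time. At each of the $kr$ steps, the conditional probability of falling into an occupied block is at most $rD/(\Delta-r)\le2rD/\Delta$. Hence the probability that some subset has at least $2r$ such steps is at most
\[\sum_{1\le r\le\delta_0\Delta}\Big(\frac{e\Delta}r\Big)^r2^{kr}\Big(\frac{2rD}\Delta\Big)^{2r}\le\sum_{r\ge1}4^{-r}<1 .\]
The claim follows.

Choose $\rho,\delta>0$ with $\delta/\delta_0^2+\rho^2/\delta_0\le k^{-2}$. Take $G$ and $s_1,\dots,s_M$ as in (\ref{av}). Let $\mathcal A=\{1,\dots,M\}^k$ and $\Delta=M^k$, and define
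\[V=G\times\mathcal A,\qquad W=\{(i,j,z,b):\ 1\le i,j\le k,\ z\in G,\ b\in\mathcal P_j\},\]
\[p_{ij}(x,a)=(i,\ j,\ xs_{a_i},\ \text{the block of $\mathcal P_j$ containing }a).\]
We identify $\Gam$ with the upper unipotent subgroup of $G$ and let it act on $x$ and $z$ by left multiplication. The preimages of $(i,j,z,b)$ are the points $(zs_{a_i}^{-1},a)$ with $a\in b$. Since $\#G<N^3$ and $k^2/D=1/2$, we have (a) and (b).

To prove (c), set
\[S_{i,z}=\{a:(zs_{a_i}^{-1},a)\in S\},\qquad U_i=\{z:\#S_{i,z}>\delta_0\Delta\}.\]
Then $\#U_i\le u$, where $u=\#S/(\delta_0\Delta)\le(\delta/\delta_0)\,\#G$. For $i\ne i'$, the number of $(x,a)\in V$ with $xs_{a_i}\in U_i$ and $xs_{a_{i'}}\in U_{i'}$ equals
\[\Delta\sum_{x\in G}(\mathcal M1_{U_i})(x)\,(\mathcal M1_{U_{i'}})(x)\le\Delta\Big(\frac{u^2}{\#G}+\rho^2u\Big)\le k^{-2}\,\#S .\]
Let $h(x,a)$ be the number of $i$ with $xs_{a_i}\in U_i$. Since $h\le1+\binom h2$, the sum of $h$ over $S$ is at most $2\,\#S$. Therefore $\sum_i\sum_{z\notin U_i}\#S_{i,z}\ge(k-2)\,\#S$. Applying the claim to each of these sets $S_{i,z}$, we obtain $\#\partial S\ge(k-2)^2\,\#S\ge(1-\eps)d\,\#S$.
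\end{proof}

If $w=p_\alpha(v)$ for some $\alpha$, we write $v\sim w$ and call $v$ a neighbor of $w$. Every point of $V$ and of $W$ is given the mass $1/\#V$. The resulting measure is denoted by $\mes$, and all integrals and norms on $V$ and $W$ refer to it.

\section{The triangular projection}

We identify $\eta\in\{0,1\}^L$ with the character $\eta(\gamma)=(-1)^{\eta\cdot\gamma}$ of $\Gam$. The characters are ordered according to the integers $\sum_l\eta_l2^{l-1}$. Let $H$ be the $N$-dimensional Euclidean space with orthonormal basis $\{e_\eta\}$, and let $U_\gamma e_\eta=\eta(\gamma)e_\eta$. The group $\Gam$ acts on $H$-valued functions on $V$, and likewise on $W$, by
\[(\gamma\cdot f)(v)=U_\gamma f(\gamma v).\]

Put $\Gam_l=\{\gamma:\gamma_1=\dots=\gamma_l=0\}$, so that $\Gam_0=\Gam$ and $\Gam_L=\{0\}$. An orbit of $\Gam_l$ is called a \emph{cell of level $l$}. For $l\ge 1$, each cell of level $l-1$ consists of two cells of level $l$. Let $E_lf$ be the average of $\gamma\cdot f$ over $\gamma\in\Gam_l$. On scalar functions, $E_l$ denotes the ordinary average over the cells of level $l$. Thus $|E_lf|\le E_l|f|$.

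Let $R_l$ be the orthogonal projection of $H$ onto the span of the $e_\eta$ with $\eta_l=1$. We define
\be\label{PQ}
P=\sum_{l=1}^LR_l(E_l-E_{l-1}),\qquad (Qf)(w)=\sum_{v\sim w}f(v).
\ee
The operator $P$ acts on functions on $V$ and on functions on $W$. The operator $Q$ maps the former to the latter, and $\|Qf\|_1\le d\|f\|_1$. For a cell $I$ of level $l$ we put
\[\Pi_If=1_I\,(f-E_lf).\]

\begin{lemma}\label{alg}
{\rm(i)} $P$ is an orthogonal projection in $L_2$, and $PE_0=0$. It commutes with $Q$ and with the maps $F\mapsto F\circ p_\alpha$.

{\rm(ii)} $P\Pi_I=\Pi_IP$ and $\|\Pi_If\|_1\le2\int_I|f|$.

{\rm(iii)} Let $\varphi:V\to\bbr$ satisfy $\varphi(\gamma v)=\chi(\gamma)\varphi(v)$ for a character $\chi$. Then $P(\varphi e_\eta)=\varphi e_\eta$ if $\chi<\eta$, and $P(\varphi e_\eta)=0$ otherwise.
\end{lemma}

\begin{proof}
The operators $E_l-E_{l-1}$ are mutually orthogonal projections. They annihilate the range of $E_0$ and commute with every $R_j$. The operator $Q$ and the compositions with $p_\alpha$ commute with $R_j$ and with the action of $\Gam$. This proves (i).

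If $I$ has level $l$, then multiplication by $1_I$ commutes with $E_j$ for $j\ge l$. Hence both $P\Pi_I$ and $\Pi_IP$ equal $\sum_{j>l}1_IR_j(E_j-E_{j-1})$. The norm bound in (ii) follows from $|E_lf|\le E_l|f|$.

In (iii), $\Gam$ acts on $\varphi e_\eta$ by the character $\chi\eta$. So $E_l-E_{l-1}$ fixes this function if $l$ is the last position at which $\chi$ and $\eta$ differ, and annihilates it otherwise. For that position, $\eta_l=1$ exactly when $\chi<\eta$.
\end{proof}

We will use the following form of the Calder\'on--Zygmund decomposition. Given $g:V\to H$ and $t>0$, put
\be\label{stop}
\tau(v)=\min\{l:E_l|g|(v)>t\},\qquad y(v)=\max_{l\le\min(\tau(v),L)}E_l|g|(v),
\ee
where $\min\emptyset=\infty$. The set $S=\{\tau<\infty\}=\{y>t\}$ is a disjoint union of \emph{stopping cells}, that is, cells of some level $l$ on which $\tau=l$. On a stopping cell, $y$ equals the average of $|g|$. By this remark, the doubling of cells, and Doob's maximal inequality,
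\be\label{yprop}
\int_Sy\le\|g\|_1,\qquad y\le2t\ \text{ where }\tau\ge1,\qquad \mes\{y>r\}\le\frac{\|g\|_1}r\quad(r>0).
\ee
Every function $f:V\to H$ can be written as
\be\label{CZ}
f=\sum_I\Pi_If+E_0(1_{\{\tau=0\}}f)+f^\flat ,
\ee
where the sum is over the stopping cells. Here $f^\flat=f$ outside $S$, $f^\flat=E_lf$ on a stopping cell of level $l\ge1$, and $f^\flat=0$ on $\{\tau=0\}$. The map $f\mapsto f^\flat$ is linear and contractive in $L_1$ and in $L_\infty$, and $\|g^\flat\|_\infty\le2t$.

For functions on $V$ or on $W$, we define the seminorm
\be\label{semi}
[f]=\min\{\|g\|_1:\ Pg=Pf\}.
\ee
Clearly $[f]\le\|f\|_1$, and $[f]\le\|Pf\|_1$ because $P^2=P$. The next lemma is Burkholder's weak type inequality \cite{Bu} in the present setting.

\begin{lemma}\label{weak}
For $f:V\to H$ and $t>0$ we have $\mes\{|Pf|>t\}\le3[f]/t$. Consequently,
\be\label{lp}
\|Pf\|_\lam\le3(1-\lam)^{-1/\lam}\,[f],\qquad0<\lam<1 .
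\ee
\end{lemma}

\begin{proof}
Take $g$ with $Pg=Pf$ and $\|g\|_1=[f]$, and apply (\ref{CZ}) to $g$. By Lemma \ref{alg}, $Pg=Pg^\flat$ outside $S$. We have $\mes S\le\|g\|_1/t$ and $\|Pg^\flat\|_2^2\le\|g^\flat\|_2^2\le2t\|g\|_1$. Chebyshev's inequality gives the first assertion. Since $\mes V=1$, integration in $t$ gives (\ref{lp}).
\end{proof}

\section{The extremal spaces}

\subsection{The basic inequality}
For $f:V\to H$ and $s>0$, let
\[e_f(s)=\min\{[f-h]:\ \|h\|_\infty\le s\}.\]
This quantity measures the part of $f$ above the height $s$ in the seminorm (\ref{semi}). We show that it decays at a power rate until it reaches the size of $[Qf]$. Put $B=32D$.

\begin{lemma}\label{step}
If $s>0$ and $s\ge2[f]/\delta$, then
\[e_f(3Bs)\le\tfrac12\,e_f(s)+[Qf].\]
\end{lemma}

\begin{proof}
The quantities $[f]$, $e_f$ and $[Qf]$ depend only on $Pf$. So we may assume that
\[f=g+h,\qquad\|h\|_\infty\le s,\qquad\|g\|_1=e_f(s)\le[f].\]
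Choose $\phi:W\to H$ with $P\phi=PQf$ and $\|\phi\|_1=[Qf]$. Define $\tau$, $y$, $S$ by (\ref{stop}) for the function $g$ and the height $t=Bs$. Then $\|f^\flat\|_\infty\le2t+s\le3Bs$, and (\ref{CZ}) gives
\be\label{red}
e_f(3Bs)\le\sum_I[\Pi_If],
\ee
the sum being over the stopping cells.

\smallskip
\emph{Step 1: leaders.} Fix an ordering of the $\Gam$-orbits in $V$. For each $w\in\partial S$ we select one neighbor $v_w$, the \emph{leader} of $w$. It is the neighbor with the smallest $\tau$. Ties are resolved in favor of the largest $y$, and remaining ties in favor of the earliest orbit. By Lemma \ref{expand}(b) this determines $v_w$, and $v_w\in S$. Moreover,
\be\label{half}
y(v_w)\ge y(v)/2\qquad\text{for every }v\sim w .
\ee
Indeed, if $\tau(v)=0$, then $\tau(v_w)=0$ and $y(v_w)\ge y(v)$. Otherwise $y(v)\le2t<2y(v_w)$.

Let $I$ be a stopping cell of level $l$ and let $1\le\alpha\le d$. The sets $\{\tau\ge l\}$ and $\{\tau=l\}$ are $\Gam_l$-invariant, and so is the restriction of $y$ to $\{\tau=l\}$. Hence, if one point $v\in I$ is the leader of $p_\alpha(v)$, the same is true of all points of $I$. In this case we call the pair $(I,\alpha)$ \emph{good}.

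\smallskip
\emph{Step 2: estimate for one cell.} If $(I,\alpha)$ is not good, we use the trivial bound
\be\label{bad}
[\Pi_If]\le2\int_I|f|\le2\int_I(y+s).
\ee
Suppose that $(I,\alpha)$ is good. Let $\sum'_v$ denote summation over the neighbors $v'\ne v$ of $p_\alpha(v)$, and put $r_\alpha(v)=\sum'_vf(v')$. Then $f=(Qf)\circ p_\alpha-r_\alpha$. By Lemma \ref{alg},
\[P\,\Pi_If=P\,\Pi_I(\phi\circ p_\alpha-r_\alpha),\]
and therefore $[\Pi_If]\le2\int_I|\phi\circ p_\alpha|+2\int_I|r_\alpha|$.

When $v$ is replaced by $\gamma v$, the points $v'$ are replaced by $\gamma v'$. So in the integral of $\sum'_v|f(v')|$ over $I$ we may replace $|f|$ by $E_l|f|$. Since $v$ is the leader, $\tau(v')\ge l$, and thus $E_l|f|(v')\le y(v')+s$. We conclude that
\be\label{good}
[\Pi_If]\le2\int_I|\phi\circ p_\alpha|+2\int_I{\sum}'_v\,\big(y(v')+s\big).
\ee

Now sum (\ref{bad}) and (\ref{good}) over all $I$ and $\alpha$. Each $w\in\partial S$ has exactly one leader and lies in the range of exactly one $p_\alpha$. With
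\[\mathcal L=\{(v,w):\ w\in\partial S,\ v\sim w,\ v\ne v_w\},\]
we obtain
\be\label{sum}
d\sum_I[\Pi_If]\le2\|\phi\|_1+\frac4{\#V}\sum_{(v,w)\in\mathcal L}\big(y(v)+s\big).
\ee

\smallskip
\emph{Step 3: use of expansion.} We have $y+s\le2s+(y-s)_+$. Since $\#\mathcal L\le Dd\,\#S$ and $\mes S\le\|g\|_1/(Bs)$,
\be\label{low}
\frac{2s\,\#\mathcal L}{\#V}\le\frac{2Dd}B\,\|g\|_1=\frac d{16}\,\|g\|_1 .
\ee

Let $Y_r=\{y>r\}$. If $r\ge s$, then $\mes Y_{r/2}\le2\|g\|_1/s\le\delta$, so Lemma \ref{expand}(c) applies to $Y_{r/2}$. If $(v,w)\in\mathcal L$ and $y(v)>r$, then by (\ref{half}) the distinct neighbors $v$ and $v_w$ of $w$ both belong to $Y_{r/2}$. The number of such pairs is therefore at most
\[\sum_{w\in\partial Y_{r/2}}\big(\#\{v\in Y_{r/2}:v\sim w\}-1\big)=d\,\#Y_{r/2}-\#\partial Y_{r/2}\le\eps d\,\#Y_{r/2}.\]
We integrate over $r\ge s$. By (\ref{yprop}),
\[\int_{s/2}^t\mes Y_r\,dr\le\|g\|_1\log2B,\qquad\int_t^\infty\mes Y_r\,dr\le\int_Sy\le\|g\|_1 .\]
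Hence
\be\label{high}
\frac1{\#V}\sum_{(v,w)\in\mathcal L}(y(v)-s)_+\le2\eps d\,(1+\log2B)\,\|g\|_1 .
\ee
Combining (\ref{sum}), (\ref{low}) and (\ref{high}), we get
\[\sum_I[\Pi_If]\le\frac2d\,[Qf]+\Big(\frac14+8\eps(1+\log2B)\Big)\,e_f(s).\]
By (\ref{const}), $\eps=2^{-10}$ and $2B=2^{31}$, so that $8\eps(1+\log2B)<1/4$. In view of (\ref{red}), the lemma is proved.
\end{proof}

\begin{theorem}\label{dec}
There is an absolute constant $r\in(1,2)$ such that every $f:V\to H$ admits a decomposition
\be\label{decomp}
Pf=Pg+u,\qquad\|g\|_1\lesssim[Qf],\qquad\|u\|_r\lesssim[f].
\ee
Moreover,
\be\label{key2}
[f]\lesssim[Qf]+\|Pf\|_{1/2}.
\ee
\end{theorem}

\begin{proof}
We may assume that $[f]=1$. Put $\beta=[Qf]$ and $s_j=(2/\delta)(3B)^j$ for $j\ge0$. By Lemma \ref{step}, $e_f(s_j)\le2^{-j}+2\beta$. Choose $g_j$ and $h_j$ with
\[Pf=Pg_j+Ph_j,\qquad\|g_j\|_1\le2^{-j}+2\beta,\qquad\|h_j\|_\infty\le s_j .\]
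Let $J$ be the least integer $j\ge0$ with $2^{-j}\le\beta$, and let $J=\infty$ if $\beta=0$. For $j<J$, consider
\[F_j=P(h_{j+1}-h_j)=P(g_j-g_{j+1}).\]
The first expression gives $\|F_j\|_2\le2s_{j+1}$. The second, together with Lemma \ref{weak}, gives $\mes\{|F_j|>t\}\le18\cdot2^{-j}/t$.

If a function $F$ satisfies $\mes\{|F|>t\}\le\min(a/t,\,b^2/t^2)$ for all $t$, then
\[\|F\|_r^r\le C(r)\,a^{2-r}b^{2(r-1)},\qquad1<r<2,\]
as one sees by splitting the distribution integral at $t=b^2/a$. Fix $r>1$ so close to $1$ that $2^{r-2}(3B)^{2(r-1)}<1$. Then $\|F_j\|_r$ is dominated by a convergent geometric sequence. Also $\|Ph_0\|_r\le\|Ph_0\|_2\le s_0$. Hence $\|Ph_j\|_r\lesssim1$ for all finite $j\le J$.

If $J<\infty$, we take $g=g_J$ and $u=Ph_J$, and then $\|g\|_1\le3\beta$. If $J=\infty$, then $Ph_j\to Pf$, and we take $g=0$ and $u=Pf$. This proves (\ref{decomp}).

Since $u=Pu$, we have $[f]\le\|g\|_1+\|u\|_1$. By (\ref{lp}), $\|u\|_{1/2}\lesssim\|Pf\|_{1/2}+[Qf]$. Define $\vartheta\in(0,1)$ by $1=\vartheta/r+2(1-\vartheta)$. H\"older's inequality $\|u\|_1\le\|u\|_r^\vartheta\|u\|_{1/2}^{1-\vartheta}$ now yields
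\[[f]\lesssim[Qf]+[f]^\vartheta\big(\|Pf\|_{1/2}+[Qf]\big)^{1-\vartheta}.\]
Young's inequality gives (\ref{key2}).
\end{proof}

\subsection{Distortion in $L_\lam$ and in $L_1$}
Let $X_L$ be the space of functions $f:V\to H$ with the seminorm
\be\label{norm}
\|f\|=\|Qf\|_1+[f],
\ee
taken modulo the functions of seminorm zero. The maps $P$ and $Q$ are well defined on $X_L$.

\begin{theorem}\label{XL}
The normed space $X_L$ has dimension at most $\Delta\,2^{4L}$, and
\[c_\lam(X_L)\lesssim\frac1{1-\lam}\quad(1/2\le\lam<1),\qquad\qquad c_1(X_L)\gtrsim L .\]
\end{theorem}

\begin{proof}
The dimension is at most $N\,\#V\le\Delta N^4$. For $1/2\le\lam<1$ we have $(1-\lam)^{-1/\lam}\lesssim(1-\lam)^{-1}$. Thus (\ref{key2}) and (\ref{lp}) give
\be\label{equiv}
\|f\|\lesssim\big(\|Qf\|_1^\lam+\|Pf\|_\lam^\lam\big)^{1/\lam}\lesssim\frac{\|f\|}{1-\lam}.
\ee
The middle expression is the quasi-norm of a subspace of $L_\lam$; see Section 2.2. This proves the first estimate.

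We turn to the second. Fix a character $\chi$. The real functions on $V$ with $\varphi(\gamma v)=\chi(\gamma)\varphi(v)$ form a space whose dimension is the number $m$ of $\Gam$-orbits in $V$. The operator $Q$ maps this space into the analogous space on $W$, which has dimension $m/2$. So its kernel has dimension at least $m/2$. Let $\varphi_\chi$ be an extreme point of the set of functions in this kernel with $|\varphi|\le1$. Then $|\varphi_\chi|=1$ on at least $m/2$ orbits, and so $\|\varphi_\chi\|_{1/2}\ge1/4$.

Put $f_{\chi\eta}=\varphi_\chi e_\eta$. Then $Qf_{\chi\eta}=0$. By Lemma \ref{alg}(iii) and (\ref{lp}),
\be\label{tri}
\|f_{\chi\eta}\|\ge\frac1{48}\quad\text{if }\chi<\eta,\qquad\qquad\|f_{\chi\eta}\|=0\quad\text{if }\chi\ge\eta .
\ee

Suppose that $\nu$ is a positive measure on $X_L^*$ such that
\[\|f\|\le\int|\langle\xi,f\rangle|\,d\nu(\xi)\le K\|f\|\qquad\text{for all }f.\]
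We regard each $\xi\in X_L^*$ as a function $V\to H$, with the pairing $\langle\xi,f\rangle=\int_V\xi\cdot f$. Given $v\in V$ and $z\in H$, take $f=\#V\cdot1_{\{v\}}z$. Since $\|f\|\le(d+1)\|f\|_1=(d+1)|z|$, we get
\[\int|\xi(v)\cdot z|\,d\nu(\xi)\le(d+1)K|z| .\]
Averaging over a standard Gaussian vector $z$, we obtain
\be\label{xi}
\int|\xi(v)|\,d\nu(\xi)\lesssim K\sqrt N\qquad\text{for every }v\in V .
\ee

Consider the $N\times N$ matrix $a(\xi)$ with entries $a_{\chi\eta}(\xi)=\langle\xi,f_{\chi\eta}\rangle$. It is upper triangular by (\ref{tri}). It is also the average over $v\in V$ of the rank one matrices $x(v)\xi(v)'$, where the column $x(v)=(\varphi_\chi(v))_\chi$ satisfies $|x(v)|\le\sqrt N$. Hence (\ref{xi}) gives
\[\int\|a(\xi)\|_{\rm tr}\,d\nu(\xi)\lesssim KN .\]
On the other hand, $\int|a_{\chi\eta}(\xi)|\,d\nu(\xi)\ge1/48$ for $\chi<\eta$. By Lemma \ref{hardy},
\[\pi\int\|a(\xi)\|_{\rm tr}\,d\nu(\xi)\ge\frac1{48}\sum_{1\le i<j\le N}\frac1{j-i+1}\gtrsim N\log N .\]
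Thus $K\gtrsim\log N$, as required.
\end{proof}

\section{Comparison of cosine transforms}

\subsection{Upper bounds}
The first lemma is the factorization argument of Maurey \cite{Ma}, with attention to the constants. For negative exponents, compare \cite{KK2}.

\begin{lemma}\label{fact}
Let $X$ be a finite-dimensional normed space.

{\rm(i)} If $1/2\le\lam<q<1$, then $c_q(X)\lesssim\dfrac{1-\lam}{1-q}\,c_\lam(X)$.

{\rm(ii)} If $-1<\lam_0\le\lam\le1/2$ and $\lam\ne0$, then $c_{3/4}(X)\le C(\lam_0)\,c_\lam(X)$.
\end{lemma}

\begin{proof}
Let $0<q<1$ and $-1<\lam<q$, $\lam\neq0$. Let $\theta,\theta_1,\theta_2,\dots$ be independent standard $q$-stable variables, and put
\[\kappa=\sup\frac{\|Y\|_\lam}{\|\theta\|_\lam},\qquad Y=\sum_ia_i|\theta_i| ,\]
where the supremum is over finite positive sequences with $\sum a_i^q\le1$. We first show that $c_q(X)\le\kappa\,c_\lam(X)$.

Let $\mu$ satisfy (\ref{dist}), and put $\sigma=\lam/q$. Denote by $\mathcal C$ the convex subset of $C(S^{n-1})$ formed by the finite sums $F(v)=\sum_i|x_i\cdot v|^q$ with $\sum\|x_i\|^q\le1$. For a strictly positive $F\in\mathcal C$, stability gives
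\[\|\theta\|_\lam\,\|F\|_{L_\sigma(\mu)}^{1/q}=\Big(\Ex\,(T^\lam\mu)\Big(\sum_i\theta_ix_i\Big)\Big)^{1/\lam}\le K\,\Big\|\sum_i\|x_i\|\,|\theta_i|\Big\|_\lam .\]
Thus $\mathcal C$ does not meet the open set
\[\mathcal U=\{F\in C(S^{n-1}):\ F>0,\ \|F\|_{L_\sigma(\mu)}>(\kappa K)^q\}.\]
This set is convex, because $\sigma<1$. By the Hahn--Banach theorem, there are a measure $\nu\ne0$ and a number $b$ such that $\int F\,d\nu\le b$ on $\mathcal C$ and $\int F\,d\nu>b$ on $\mathcal U$. The measure $\nu$ is positive, since $\mathcal U$ is stable under addition of nonnegative functions. Then $b>0$, and we normalize $b=(\kappa K)^q$.

The inequality on $\mathcal C$ gives $(T^q\nu)(x)\le(\kappa K\|x\|)^q$. The inequality on $\mathcal U$ gives, by homogeneity, $\int F\,d\nu\ge\|F\|_{L_\sigma(\mu)}$ for all continuous $F>0$. Take $F(v)=|x\cdot v|^q+\epsilon$ and let $\epsilon\to0$. We obtain $(T^q\nu)(x)\ge(T^\lam\mu)(x)^{q/\lam}\ge\|x\|^q$. Hence $c_q(X)\le\kappa K$.

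It remains to estimate $\kappa$. We have
\[\Pb(|\theta|>t)\le t\int_0^{2/t}(1-e^{-s^q})\,ds\le4t^{-q},\]
so that $\sum_i\Pb(a_i|\theta_i|>t)\le4t^{-q}$. Split $Y$ into the terms which are at most $1$ and the remaining ones. For $0<\lam<q$, Jensen's inequality and the subadditivity of $t^\lam$ give
\be\label{Y}
\Ex Y^\lam\le\Big(\frac4{1-q}\Big)^\lam+\frac{4q}{q-\lam}.
\ee
If $\lam\ge1/2$, then also
\[\Ex|\theta|^\lam=\frac{\int_0^\infty(1-e^{-s^q})s^{-1-\lam}\,ds}{\int_0^\infty(1-\cos s)s^{-1-\lam}\,ds}\ge\frac1{9(q-\lam)}.\]
Consequently $\kappa\lesssim1+(q-\lam)^{1/\lam}/(1-q)\lesssim(1-\lam)/(1-q)$, which proves (i).

For (ii), take $q=3/4$ and assume, as we may, that $\lam_0<0$. Then $\|Y\|_\lam\le\|Y\|_{1/2}\lesssim1$ by (\ref{Y}), while $\|\theta\|_\lam\ge\|\theta\|_{\lam_0}>0$.
\end{proof}

\begin{lemma}\label{john}
If $\dim X=n$ and $1/2\le q<1$, then $c_1(X)\le n^{3(1-q)}c_q(X)$.
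\end{lemma}

\begin{proof}
By John's theorem we can choose coordinates in which $|x|/\sqrt n\le\|x\|\le|x|$. Let $\|x\|\le(T^q\nu)(x)^{1/q}\le K\|x\|$. Since $\sum_i|v_i|^q\ge1$ on the sphere, the total mass of $\nu$ is at most $nK^q$. H\"older's inequality gives
\[(T^1\nu)(x)\ge(nK^q)^{-(1-q)/q}\,\|x\| .\]
In the other direction,
\[(T^1\nu)(x)\le|x|^{1-q}\,(T^q\nu)(x)\le n^{(1-q)/2}K^q\,\|x\| .\]
The ratio of the two constants is $Kn^{(1-q)(1/2+1/q)}\le Kn^{3(1-q)}$.
\end{proof}

\begin{corollary}\label{upper}
Under the assumptions of Theorem \ref{main}, every $n$-dimensional normed space satisfies
\[c_q(X)\le C(\lam_0)\Big(1+(1-\lam)\min\Big\{\log n,\frac1{1-q}\Big\}\Big)c_\lam(X).\]
For $\lam\ge1/2$ the constant is absolute.
\end{corollary}

\begin{proof}
Let $\lam\ge1/2$ and put $q_n=1-1/\log n$. If $q\le q_n$, apply Lemma \ref{fact}(i). If $q>q_n$, put $q'=\max(\lam,q_n)$. By (\ref{mono}) and Lemma \ref{john}, $c_q\le c_1\le e^3c_{q'}$. Now either $q'=\lam$, or $c_{q'}\lesssim(1-\lam)(\log n)\,c_\lam$ by Lemma \ref{fact}(i).

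If $\lam<1/2$, then $c_{1/2}\le c_{3/4}\le C(\lam_0)c_\lam$. We combine this with (\ref{mono}) when $q\le1/2$, and with the case already proved when $q>1/2$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{exam}]
If $n<2^8\Delta$, we take the Euclidean space, for which all $c_q$ equal $1$. Otherwise let $L\ge2$ be the largest integer with $\Delta2^{4L}\le n$, so that $L\asymp\log n$. Let $X$ be the $\ell_1$-sum of $X_L$ and $\ell_1^{\,n-\dim X_L}$. By Theorem \ref{XL},
\[c_1(X)\gtrsim\log n,\qquad c_q(X)\lesssim(1-q)^{-1}\quad(1/2\le q<1).\]
Corollary \ref{upper} and (\ref{mono}) give $c_q(X)\le c_1(X)\lesssim c_{1/2}(X)\log n\lesssim\log n$ for all $q$. For $1/2\le q<1$, the same corollary gives
\[c_q(X)\gtrsim\frac{c_1(X)}{1+(1-q)\log n}\gtrsim\min\Big\{\log n,\frac1{1-q}\Big\}.\]
Finally, for $q<1/2$ we have $1\le c_q(X)\le c_{1/2}(X)\lesssim1$.
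\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bound is Corollary \ref{upper}. The Euclidean space shows that the supremum is at least $1$. The space of Theorem \ref{exam} shows that it is at least a constant multiple of $(1-\lam)\min\{\log n,(1-q)^{-1}\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kw}]
Let $r$ be the exponent from Theorem \ref{dec}. Let $X_\infty$ be the completion of the space of finitely supported sequences $f=(f_L)_{L\ge2}$, $f_L\in X_L$, in the norm
\[\|f\|_{X_\infty}=\sum_L\|Qf_L\|_1+\Big(\sum_L\|f_L\|^r\Big)^{1/r}.\]
It contains a $2$-isomorphic copy of each $X_L$. By Theorem \ref{XL} it does not embed into $L_1$. By Theorem \ref{XL} and Corollary \ref{upper}, $c_q(X_L)\gtrsim L/(1+(1-q)L)$ for $1/2\le q<1$. So the distortion of $X_\infty$ in $L_q$ is at least a constant multiple of $(1-q)^{-1}$.

For the upper bound it suffices to consider $1/2\le q<1$. Regard all $Pf_L$ as functions on the product of the corresponding probability spaces $V$, and put
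\[\Phi(f)=\sum_L\|Qf_L\|_1+\Big\|\Big(\sum_L|Pf_L|^r\Big)^{1/r}\Big\|_q .\]
Since $L_1(\ell_2)$ and $\ell_r(\ell_2)$ embed isometrically into $L_q$, the function $\Phi$ is within a factor $2$ of the quasi-norm of a subspace of $L_q$. By the reverse Minkowski inequality, the last term is at least $(\sum_L\|Pf_L\|_q^r)^{1/r}$. Hence (\ref{key2}) gives $\|f\|_{X_\infty}\lesssim\Phi(f)$.

Conversely, write $Pf_L=Pg_L+u_L$ as in (\ref{decomp}). The function $(\sum|u_L|^r)^{1/r}$ has $L_r$ norm at most $C\|f\|_{X_\infty}$. Put $a=3\sum\|g_L\|_1\lesssim\|f\|_{X_\infty}$. By Lemma \ref{weak}, $\sum_L\Pb(|Pg_L|>t)\le a/t$. Truncating each term at the height $t$, we obtain
\[\Pb\Big(\sum_L|Pg_L|^r>t^r\Big)\le\frac at+\frac1{t^r}\int_0^tr\,s^{r-1}\,\frac as\,ds\lesssim\frac at .\]
Integration in $t$ shows that $\Phi(f)\lesssim(1-q)^{-1}\|f\|_{X_\infty}$.
\end{proof}

\begin{remark}
Theorem \ref{main} is an isomorphic statement. The middle term of (\ref{equiv}) is equivalent to a norm, but we do not claim that it is convex. Our argument does not decide whether the order $\log n$ is also attained by norms which are exactly of the form $(T^\lam\mu)^{1/\lam}$ with $\mu\ge0$.
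\end{remark}

\end{document}
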